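\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage[margin=1.2in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\err}{err}
\newcommand{\E}{\mathbb{E}}
\newcommand{\EE}{\mathbf{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\HH}{\mathbb{H}_{\Delta,k}}

\title{The exact threshold for zeros and for approximate counting of independent sets in hypergraphs of even uniformity}
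\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the independence polynomial of $k$-uniform hypergraphs of maximum degree $\Delta$ near the positive real axis. For graphs, zeros and computational hardness both begin at $\lambda_c(\Delta)=(\Delta-1)^{\Delta-1}/(\Delta-2)^\Delta$. We show that for every even $k$ both begin exactly at the solution of $(1+1/\lambda)^{k/2}=1+1/\lambda_c(\Delta)$, provided that $\Delta$ is large in terms of an upper bound on $\lambda$. In particular, we determine the complexity of approximately counting independent sets for all but finitely many pairs $(k,\Delta)$ with $k$ even: the hardness result of Bez\'akov\'a et al.\ is exactly tight. For fixed odd $k$ we show that the threshold has order $\Delta^{-2/(k+1)}$, which is polynomially larger than the range $\Delta^{-2/k}$ given by counting versions of the local lemma.
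\end{abstract}

\section{Introduction}
A hypergraph $\cH=(V,E)$ is $k$-uniform if each of its edges consists of $k$ vertices. A set of vertices is independent if it contains no edge, and the independence polynomial of $\cH$ is
\[
    Z(\cH;\lambda)=\sum_{I\text{ independent}}\lambda^{|I|}.
\]
We write $\HH$ for the class of $k$-uniform hypergraphs in which every vertex lies in at most $\Delta$ edges.

For graphs the behaviour at positive $\lambda$ is governed by a single number, $\lambda_c(\Delta)=\frac{(\Delta-1)^{\Delta-1}}{(\Delta-2)^\Delta}$. Below it $Z$ can be approximated efficiently \cite{Weitz} and the zeros stay away from the real axis \cite{PetersRegts}. Above it approximation is NP-hard \cite{SlySun} and zeros accumulate on every point \cite{BBGPR}. Continuing the work of Galvin, McKinley, Perkins, Sarantis and Tetali \cite{GMPST}, Bencs and Buys \cite{BencsBuys} proved that a neighborhood of $[0,\lambda_c(\Delta))$ is zero-free for all hypergraphs of maximum degree $\Delta$.

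This is optimal when edges of size two are allowed. Larger edges are weaker constraints, and locating the threshold for $\HH$ has been a long-standing problem, especially at $\lambda=1$ \cite{BDK,LiuLu,BGGGS,HSZ,FGWWY}. In that case Hermon, Sly and Zhang \cite{HSZ} gave a randomized algorithm for $\Delta\le c\,2^{k/2}$ with a small constant $c$, while Bez\'akov\'a, Galanis, Goldberg, Guo and \v{S}tefankovi\v{c} \cite{BGGGS} proved hardness for $\Delta\ge5\cdot2^{k/2}$. Liu, Wang, Yin and Yu \cite{LWYY} proved zero-freeness around $[0,\lambda]$ for $\Delta\le(1+1/\lambda)^{k/2}/\mathrm{poly}(k)$.

Our main result gives the exact threshold for even $k$. Let $\lambda_c(k,\Delta)$ be the positive solution of
\[
    \left(1+\frac1\lambda\right)^{k/2}=1+\frac{1}{\lambda_c(\Delta)}.
\]

\begin{theorem}\label{thm: main}
For every $\lambda_0>0$ there is a $\Delta_0(\lambda_0)$ such that the following holds for all $\Delta\ge\Delta_0(\lambda_0)$ and all $k\ge2$. There is an open set $U\subseteq\mathbb{C}$ containing $[0,\lambda_0]\cap[0,\lambda_c(k,\Delta))$ such that $Z(\cH;\lambda)\ne0$ for all $\cH\in\HH$ and $\lambda\in U$.
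\end{theorem}

The constant $\Delta_0$ does not depend on $k$, and nothing is assumed about the way in which edges intersect.

For even $k=2r$ the interval cannot be extended, because of a construction from \cite{BGGGS}. Replace every vertex of a graph $G$ by $r$ vertices, so that every edge of $G$ becomes an edge of size $k$. The resulting hypergraph $G^{(r)}$ has the same maximum degree as $G$, and
\begin{equation}\label{eq: blowup}
    Z(G^{(r)};\lambda)=\big((1+\lambda)^r-\lambda^r\big)^{|V(G)|}\,Z\left(G;\frac{1}{(1+1/\lambda)^r-1}\right).
\end{equation}
The change of variable is an open map that sends $[\lambda_c(k,\Delta),\infty)$ onto $[\lambda_c(\Delta),\infty)$. Let $\mathcal{U}_{\Delta,k}$ be the largest open set that is zero-free for $\HH$. Together with \cite{BBGPR} we obtain the following.

\begin{corollary}
Let $k$ be even and $\Delta\ge\Delta_0(\lambda_0)$. Then $\lambda\in[0,\lambda_0]$ belongs to $\mathcal{U}_{\Delta,k}$ if and only if $\lambda<\lambda_c(k,\Delta)$.
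\end{corollary}

\begin{remark}
Some lower bound on $\Delta$ is necessary. Let $w\approx0.720$ solve $6w^3=1+w+w^2$. At $\lambda=w(1-w)^{-1}(1-w^3)^{-2}\approx6.54$ the recursion for $4$-uniform linear hypertrees of degree $3$ has a fixed point with multiplier $-1$, so zeros accumulate there by \cite[Section 6]{BencsBuys}. On the other hand, $\lambda_c(4,3)=4+2\sqrt5\approx8.47$.
\end{remark}

\subsection{Odd uniformity}
For fixed $k$ we have $\lambda_c(k,\Delta)\sim(e/\Delta)^{2/k}$. The order $\Delta^{-2/k}$ is also what one obtains from \cite{LWYY} and from the recent counting local lemmas \cite{LWYZZ,JMP}. Our second result shows that for odd $k$ this exponent is not the right one.

\begin{theorem}\label{thm: odd}
Let $k\ge2$, $\Delta\ge1$ and $\lambda_0>0$ satisfy
\[
    40k\Delta\left(\frac{\lambda_0}{1+\lambda_0}\right)^{\lceil k/2\rceil}\le1.
\]
Then $[0,\lambda_0]\subseteq\mathcal{U}_{\Delta,k}$.
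\end{theorem}

The exponent $\lceil k/2\rceil$ matches the onset of hardness. For $k=2r+1$, add a new vertex to every edge of $G^{(r)}$ and put $p=\lambda/(1+\lambda)$. Summing over the new vertices gives the antiferromagnetic two-spin system on $G$ with tree recursion
\[
    R\mapsto\frac{p^r}{1-p^r}\left(1-\frac{pR}{1+R}\right)^{\Delta-1}.
\]
If $\Delta p^{r+1}\to3$ as $\Delta\to\infty$, then the multiplier of the positive fixed point tends to $-y$, where $ye^y=3$. Since $y>1$, approximation is NP-hard for large $\Delta$ by \cite{SlySun}.

\begin{question}
What are the exact thresholds for zeros and for approximate counting when $k$ is odd? Our results do not determine them, and do not show that they coincide.
\end{question}

\subsection{Algorithmic consequence}
Suppose that a connected open set $U\ni0$ is zero-free for a class of hypergraphs of bounded degree and bounded edge size. Then Barvinok's interpolation method \cite{Barvinok}, with coefficients computed as in \cite{PatelRegts,LSS1,GMPST}, gives for every $\lambda\in U$ a deterministic fully polynomial time approximation scheme (FPTAS) for $Z(\cH;\lambda)$ on that class. In the other direction, \eqref{eq: blowup} transfers the hardness result of \cite{SlySun}. Theorem~\ref{thm: main} thus extends the dichotomy for graphs to all even $k$.

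\begin{corollary}
Let $k$ be even, $\Delta\ge\Delta_0(\lambda_0)$ and $0<\lambda\le\lambda_0$. If $\lambda<\lambda_c(k,\Delta)$, then there is an FPTAS for $Z(\cH;\lambda)$ on $\HH$. If $\lambda>\lambda_c(k,\Delta)$, then there is not even a randomized approximation scheme, unless $\mathrm{NP}=\mathrm{RP}$.
\end{corollary}

Now take $\lambda=1$. The equality $\lambda_c(k,\Delta)=1$ never holds for even $k$, as $1/\lambda_c(\Delta)$ is not an integer. Degrees below $\Delta_0(1)$ are covered as soon as $k$ is so large that $\lambda_c(k,\Delta_0(1))>1$.

\begin{corollary}\label{cor: counting}
The following holds for all but finitely many pairs $(k,\Delta)$ with $k$ even and $\Delta\ge3$. The number of independent sets of $\cH\in\HH$ has an FPTAS if
\[
    \frac{(\Delta-2)^\Delta}{(\Delta-1)^{\Delta-1}}<2^{k/2}-1,
\]
and otherwise it has no randomized approximation scheme, unless $\mathrm{NP}=\mathrm{RP}$.
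\end{corollary}

The transition occurs at $\Delta=e\,2^{k/2}+O(1)$. Equivalently, this is the threshold for counting solutions of monotone $k$-CNF formulas in which every variable occurs at most $\Delta$ times. The hardness half of Corollary~\ref{cor: counting} is due to \cite{BGGGS}.

\subsection{Overview of the paper}
In the Weitz hypertree used in \cite{LiuLu,BencsBuys}, conditioning on occupied vertices shortens edges, and the shortened edges pile up until one is back at the case of graphs. We keep only those shortened edges that resemble a vertex of $G$ in \eqref{eq: blowup}, and we remove all others by exact identities.

In Section~\ref{sec: pre} we introduce two such identities. In Section~\ref{sec: odd} we use them to prove Theorem~\ref{thm: odd}; there no shortened edge needs to be kept.

In Section~\ref{sec: cores} we define the sets that are kept, which we call cores, and show that few of them pass through any vertex. In Section~\ref{sec: reduction} we give five rules that remove everything else.

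In Section~\ref{sec: main} we prove Theorem~\ref{thm: main} by a contraction argument. If a fraction $t$ of the edges at a core deviate from the pattern of \eqref{eq: blowup}, then the contraction improves by a constant times $t$, while the five rules lose only a small multiple of $t$. This is why the threshold comes out exactly.

Several ingredients are taken from earlier work. Comparing complex ratios with real ones is a device of Liu, Sinclair and Srivastava \cite{LSS2}. Induction over constraints rather than vertices is central in \cite{WangYin,LWYZZ}. Our contraction is measured by a combination of the square root potential of \cite{LLY} and the logarithmic coordinate used in \cite[Section 4]{BencsBuys}, both adapted to the size of a core.

\section{Preliminaries}\label{sec: pre}
\subsection{Systems}
Fix $\cH=(V,E)\in\HH$ and $p\in(0,1)$. Let $\sigma\subseteq V$ contain each vertex independently with probability $p$, and let $1_S$ be the indicator of the event $S\subseteq\sigma$.

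\begin{definition}
A \emph{system} is a set $\cG$ of subsets of edges of $\cH$ such that every vertex lies in at most $\Delta$ members of $\cG$. Its \emph{size} is $\sum_{S\in\cG}(1+|S|)$. We put
\[
    g_\cG=\prod_{S\in\cG}(1-1_S),\qquad P(\cG)=\E[g_\cG],\qquad \vol(\cG)=\sum_{S\in\cG}p^{|S|}.
\]
For $J\subseteq Q\subseteq V$ we put $\cG[Q,J]=\{S\setminus Q: S\in\cG,\ S\cap Q\subseteq J\}$ and $\cG/Q=\cG[Q,Q]$.
\end{definition}

The word \emph{edge} always refers to a member of $E$, and $\cG-S$ stands for $\cG\setminus\{S\}$. Given $\sigma\cap Q=J$, the conditional expectation of $g_\cG$ is $P(\cG[Q,J])$. If $\emptyset\in\cG$, then $P(\cG)=0$. Otherwise $P(\cG)>0$, and Harris' inequality gives
\begin{equation}\label{eq: Harris}
    0\le\mu(\cG,S):=1-\frac{P(\cG)}{P(\cG-S)}\le p^{|S|}\qquad(S\in\cG).
\end{equation}
Each $P(\cG)$ is a polynomial in $p$, and $P(E)=(1-p)^{|V|}Z(\cH;p/(1-p))$. A tilde denotes evaluation at a complex number $\tilde p$ close to $p$. A disk around $0$ is zero-free \cite{GMPST,BencsBuys}. For both theorems it is therefore enough to show, for each relevant $p>0$, that $\tilde P(E)\ne0$ on a neighborhood of $p$ that does not depend on $\cH$.

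\subsection{Expansions}
An \emph{expansion} of $\cG$ is an identity $P(\cG)=\sum_ic_iP(\cG_i)$ of rational functions of $p$, where the $\cG_i$ are systems of smaller size whose edges all belong to $\cG$. Terms with $\emptyset\in\cG_i$ are always omitted. We divide the terms into \emph{main terms}, whose coefficients are nonnegative with sum at most $1$, and \emph{side terms}. The \emph{side weight} is the sum of $|c_i|$ over the side terms.

Side terms come from the following identity, valid for $\cN=\{S_1,\dots,S_n\}$:
\begin{equation}\label{eq: first}
    1-g_\cN=\sum_{i=1}^n1_{S_i}\,g_{\{S_1,\dots,S_{i-1}\}}.
\end{equation}
The \emph{deletion} of $B\in\cG$ is the expansion
\begin{equation}\label{eq: deletion}
    P(\cG)=P(\cG-B)-p^{|B|}P\big((\cG-B)/B\big),
\end{equation}
with one main term and side weight $p^{|B|}$. Let $Q$ be a set that meets a member of $\cG$, and let $\cN=\{S_1,\dots,S_n\}\subseteq\cG$. The \emph{exposure of $Q$ after removing $\cN$} is the expansion
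\begin{equation}\label{eq: exposure}
    P(\cG)=\sum_{J\subseteq Q}p^{|J|}(1-p)^{|Q\setminus J|}P\big((\cG\setminus\cN)[Q,J]\big)-\sum_{i=1}^np^{|S_i|}P\big((\cG\setminus\{S_i,\dots,S_n\})/S_i\big).
\end{equation}
The first sum consists of the main terms, and the side weight is $\vol(\cN)$. If $Q\in\cG\setminus\cN$, then the term $J=Q$ is omitted, so the main coefficients sum to at most $1-p^{|Q|}$.

For given parameters, the coefficients of all expansions in this paper come from a finite list that does not depend on $\cH$. Each of them is either identically zero, or finite and nonzero on $(0,1)$. Given a small $\epsilon>0$, we may thus assume that $\tilde p$ is so close to $p$ that
\begin{equation}\label{eq: close}
    |\tilde c-c|\le\epsilon^2|c|
\end{equation}
for every coefficient $c$, and also for $c=p,\dots,p^k$. For a system $\cF$ with $P(\cF),\tilde P(\cF)\neq0$ we put
\[
    \err_\cF(\cG)=\left|\frac{\tilde P(\cG)}{\tilde P(\cF)}-\frac{P(\cG)}{P(\cF)}\right|.
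\]

\begin{lemma}\label{lem: propagation}
Let $K\ge1$ and $\epsilon<1/2$. Let $\mathfrak{S}$ be a set of systems and let $\Psi:\mathfrak{S}\to\mathbb{R}$ satisfy $P(\cG)\le e^{\Psi(\cG)}P(\cF)$. Suppose that each $\cG\in\mathfrak{S}$ either satisfies $\err_\cF(\cG)\le K\epsilon e^{\Psi(\cG)}$, or has an expansion into members of $\mathfrak{S}$ with
\[
    \sum_i|c_i|e^{\Psi(\cG_i)-\Psi(\cG)}\le1-2\epsilon.
\]
Then $\err_\cF(\cG)\le K\epsilon e^{\Psi(\cG)}$ for all $\cG\in\mathfrak{S}$.
\end{lemma}
\begin{proof}
We use induction on the size. In the second case \eqref{eq: close} gives
\[
    \err_\cF(\cG)\le\sum_i|c_i|e^{\Psi(\cG_i)}\big((1+\epsilon^2)K\epsilon+\epsilon^2\big)\le(1-2\epsilon)(1+2\epsilon)K\epsilon e^{\Psi(\cG)}.\qedhere
\]
\end{proof}

\section{A zero-free region for every uniformity}\label{sec: odd}

\begin{proof}[Proof of Theorem~\ref{thm: odd}]
Let $s=\lceil k/2\rceil$, let $40k\Delta p^s\le1$, and let $\epsilon$ be small in terms of $k,\Delta,p$. We prove by induction on $|\cG|$ that for $f\in\cG\subseteq E$
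\[
    \frac{\tilde P(\cG)}{\tilde P(\cG-f)}=\frac{P(\cG)}{P(\cG-f)}e^z\qquad\text{with }|z|\le20\epsilon p^k.
\]
In particular $\tilde P(\cG)\ne0$. Put $\cF=\cG-f$. We apply Lemma~\ref{lem: propagation} with $K=1$ to the systems $\cG'$ whose edges belong to $\cF$, using
\[
    \Psi(\cG')=20\vol(\cF\setminus\cG')+\frac{|\cG'\setminus\cF|}{k\Delta}.
\]
With $v=\vol(\cF\setminus\cG')$, inequality \eqref{eq: Harris} gives $P(\cG')\le P(\cG'\cap\cF)\le e^{2v}P(\cF)$. If $\emptyset\in\cG'$, then the error is zero. If $\cG'\subseteq\cF$, then by induction it is at most $e^{2v}(e^{20\epsilon v}-1)\le\epsilon e^{20v}$.

Otherwise let $B\in\cG'\setminus\cF$. If $|B|\ge s$, we delete $B$. If $|B|<s$, we expose $B$ after removing the edges of $\cG'$ that meet it. A side term loses at most $2k\Delta$ edges and gains at most $k\Delta$ other members, so $\Psi$ increases by at most $2$. In the first case the sum in Lemma~\ref{lem: propagation} is therefore at most
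\[
    e^{-1/(k\Delta)}+\frac{e^2}{40k\Delta}<1.
\]
In the second case put $b=p^{|B|}$. Since $|B|\le k-s$, we have $k\Delta p^k\le b/40$. In a main term $\Psi$ increases by at most $b/2$, so the sum is at most
\[
    (1-b)e^{b/2}+\frac{e^2b}{40}\le1-\frac b4\le1-\frac{p^k}{4}.
\]
Hence the lemma applies for small $\epsilon$. As $\Psi(\cF/f)\le2$, we get $\err_\cF(\cF/f)\le e^2\epsilon$. Finally,
\[
    \frac{P(\cG)}{P(\cF)}=1-p^k\frac{P(\cF/f)}{P(\cF)}\ge\frac12,
\]
so $|z|\le(2e^2\epsilon+O(\epsilon^2))p^k\le20\epsilon p^k$.
\end{proof}

\section{Cores}\label{sec: cores}
\subsection{Notation}\label{sec: notation}
For the rest of the paper we fix $p_0<1$ and write $r=k/2$, $d=\Delta-1$ and $q=p^r$. We assume that
\begin{equation}\label{eq: standing}
    p\le p_0\qquad\text{and}\qquad\lambda_c(\Delta+1)\le\frac{q}{1-q}<\lambda_c(\Delta).
\end{equation}
Let $\beta>0$ be sufficiently small in terms of $p_0$, and put
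\[
    \delta=\beta^2,\qquad u_*=\frac{12}{\beta},\qquad\gamma=\frac{\delta}{2u_*},\qquad M=e^{\sqrt{\log\Delta}}.
\]
We take $\Delta$ sufficiently large in terms of $p_0$ and $\beta$. Constants in $O(\cdot)$ depend only on $p_0$, and those in $O_*(\cdot)$ may also depend on $\beta$. We write $o(1)$ for a quantity that tends to $0$ as $\Delta\to\infty$ with $p_0,\beta$ fixed, uniformly in everything else, and $o(t)$ means $o(1)\cdot t$.

From \eqref{eq: standing} we get $q\Delta=e+o(1)\le3$ and $k=O(\log\Delta)$. Moreover $p/k=q^{2/k}/k=o(1)$. For $S\subseteq V$ let
\[
    u(S)=p^{|S|}/q.
\]
We call $S$ \emph{long} if $u(S)<\delta$ and \emph{short} if $|S|<2r/3$. Edges are long. A set that is not long has at most $(1+o(1))r$ vertices. If $\delta\le u(S)\le u_*$, then $|S|=(1+o(1))r$.

\subsection{Active sets}
For a set $B$ that is not long let $E_B=\{f\in E:|f\cap B|>r/2\}$, so that $|E_B|\le4\Delta$. For $Y\supseteq B$ define the random variable
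\[
    \Phi_{B,Y}=\sum_{f\in E_B}\E[1_f\mid\sigma\cap Y].
\]
It is increasing in $\sigma$, and $\E[\Phi_{B,Y}]\le4\Delta q^2\le12q$.

\begin{definition}
A set $B$ is \emph{active} if it is not long and
\[
    \E\big[\min(1,\Phi_{B,Y})\mid B\subseteq\sigma\big]>\beta
\]
for all $Y\supseteq B$ with $|Y|\le M$.
\end{definition}

An active set satisfies $\beta p^{|B|}\le12q$, so $\delta\le u(B)\le u_*$. We define the \emph{distance} between two sets $B,B'$ as $|B\triangle B'|\log(1/p)$.

\begin{lemma}\label{lem: packing}
Let $X\subseteq V$ with $|X|=O_*(k)$. The active sets $B$ with $|B\setminus X|\le r/4$ can be covered by $O_*(1)$ balls of radius $O_*(1)$ whose centers are active.
\end{lemma}
\begin{proof}
Let $|X|\le bk$ with $b\ge1$, and let $n=\lceil48b/(\beta\delta)\rceil$. Suppose that $B_1,\dots,B_n$ are such sets and that $p^{|B_i\cup B_j|}\le\beta\delta q/n$ for $i\ne j$. Let $Y$ be their union, so that $|Y|\le M$. Every edge in $E'=\bigcup_iE_{B_i}$ has at least $r/4$ vertices in $X$, and hence $|E'|\le8b\Delta$. For $\Phi=\min(1,\sum_{f\in E'}\E[1_f\mid\sigma\cap Y])$ we obtain
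\[
    24bq\ge\E[\Phi]\ge\sum_i\E[\Phi1_{B_i}]-\sum_{i<j}p^{|B_i\cup B_j|}>\frac{n\beta\delta q}{2},
\]
a contradiction. So a maximal family with this separation property has fewer than $n$ members. Every set $B$ under consideration satisfies $p^{|B\cup B_i|}>\beta\delta q/n$ for a member $B_i$ of that family. It remains to use $|B\triangle B_i|=2|B\cup B_i|-|B|-|B_i|$ and $u(B),u(B_i)\le u_*$.
\end{proof}

Join two active sets if their distance is at most $6\log M$. We call the connected components of the resulting graph \emph{classes}.

\begin{lemma}\label{lem: class}
Two sets in the same class differ in $o(r)$ vertices.
\end{lemma}
\begin{proof}
Apply Lemma~\ref{lem: packing} with $X$ equal to an active set $B_0$. Consider a path from $B_0$ all of whose sets $B$ satisfy $|B\setminus B_0|\le r/4$. It stays inside $O_*(1)$ balls of radius $O_*(1)$, so it ends at distance $O_*(\log M)=o(\log(1/q))$ from $B_0$. Its last set, and every neighbor of that set, thus differs from $B_0$ in $o(r)$ vertices. By induction on the length, every path from $B_0$ is of this kind.
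\end{proof}

\subsection{Sparsity of cores}

\begin{definition}
A vertex $w$ of an active set $B$ is \emph{tied} to $B$ if $\sum_{f\in E:\,w\in f}p^{|f\setminus B|}\ge\gamma$. For a class $\cC$ let $T(\cC)$ be the set of vertices that are tied to some member of $\cC$. A \emph{core} is an active set $B$ with $B\subseteq T(\cC)$, where $\cC$ is the class of $B$.
\end{definition}

\begin{lemma}\label{lem: cores}
There is a $c_*>0$, depending only on $\beta$, and an $L=(\log\Delta)^{O_*(1)}$ such that the following hold.
\begin{enumerate}
\item Every vertex lies in at most $L$ cores.
\item If $C$ and $C'$ are intersecting cores and $C'\not\subseteq C$, then some vertex in $C$ and some vertex outside $C$ lie together in at least $c_*\Delta$ edges.
\end{enumerate}
\end{lemma}
\begin{proof}
Put $c_*=\gamma\delta/12$. Let $X_w$ be the set of vertices that lie in at least $c_*\Delta$ of the edges through $w$. Then $|X_w|\le k/c_*$. We claim that
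\begin{equation}\label{eq: Xw}
    |B'\setminus X_w|\le r/4\qquad\text{for all }w\in T(\cC)\text{ and }B'\in\cC.
\end{equation}
Let $w$ be tied to $B\in\cC$. In the defining sum, the edges with $|f\cap B|<0.99r$ contribute at most $\Delta q^{1.01}\le\gamma/2$, and each edge contributes at most $q/\delta$. So at least $2c_*\Delta$ edges through $w$ have $|f\cap B|\ge0.99r$. By Lemma~\ref{lem: class} each of them misses at most $0.02r$ vertices of $B'$. Hence at most $0.04r$ vertices of $B'$ are missed by more than half of them, which proves \eqref{eq: Xw}.

It follows from \eqref{eq: Xw} that $T(\cC)\subseteq\bigcup_{v\in B'}X_v$, so $|T(\cC)|=O_*(k^2)$. By \eqref{eq: Xw} and Lemma~\ref{lem: packing} with $X=X_w$, a core through $w$ is at distance $O_*(1)$ from one of $O_*(1)$ active sets. It lies in the class $\cC$ of that set. Since $p\le p_0$, it arises from that set by removing $O_*(1)$ vertices and adding $O_*(1)$ vertices of $T(\cC)$. As $k=O(\log\Delta)$, this proves the first part.

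For the second part take $w\in C\cap C'$ and $w'\in C'\setminus C$. By \eqref{eq: Xw} there is a $v\in C'\cap X_w\cap X_{w'}$. We use the pair $v,w'$ if $v\in C$, and the pair $w,v$ otherwise.
\end{proof}

\section{Reduction to standard systems}\label{sec: reduction}
A member of a system is \emph{pending} if it is neither an edge nor a core. A system without pending members is \emph{standard}.

\subsection{The five rules}
Let $\cG$ be a system that is not standard and does not contain $\emptyset$. We expand it by the first of the following rules that applies.

\paragraph{Rule 1.} If a pending member $B$ is long, then delete $B$.

\paragraph{Rule 2.} If a vertex $v$ lies in $n\ge M$ pending members, then expose $\{v\}$ after removing the set $\cN$ of edges and cores in $\cG$ that contain $v$.

\paragraph{Rule 3.} If a pending member $B$ is short, then expose $B$ after removing the set $\cN$ of edges and cores in $\cG$ that meet $B$.

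\medskip
By Lemma~\ref{lem: cores}, the side weight in Rules 2 and 3 is
\begin{equation}\label{eq: side23}
    \vol(\cN)\le k(\Delta q^2+Lu_*q)\le q(\log\Delta)^{O_*(1)}.
\end{equation}
If Rules 1--3 do not apply, then every vertex lies in at most $M+L$ members of $\cG$ that are not edges, and each such member $S$ has $p^{|S|}\le q^{2/3}$.

\paragraph{Rule 4.} If a pending member $B$ is not active, then use the following expansion.

\begin{lemma}\label{lem: rule4}
There is an expansion with the single main term $(1-a)P(\cG-B)$, where $0\le a\le p^{|B|}$, and with side weight at most $\min(2\beta a,24q)+o(q)$.
\end{lemma}
\begin{proof}
Let $Y_0$ be a set witnessing that $B$ is not active. Let $\cL$ consist of the members of $\cG-B$ that meet $B$ and are not edges. Let $Y$ be the union of $Y_0$ and the members of $\cL$, so that $|Y|\le\Delta^{o(1)}$. By Jensen's inequality
\begin{equation}\label{eq: inactive}
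    \E\big[\min(1,\Phi_{B,Y})\mid B\subseteq\sigma\big]\le\beta.
\end{equation}
Split the remaining members of $\cG-B$ into $\cN_1=\cG\cap E_B$, the set $\cN_2$ of other members that meet $Y$, and the set $\cN_0$ of members disjoint from $Y$. Write $g_i=g_{\cN_i}$ and $h=g_\cL$, and put $a=\E[1_Bh]/\E[h]$. Then $a\le p^{|B|}$ by Harris' inequality, and $\E[(1_B-a)hg_0]=0$ by independence. Therefore
\begin{align*}
    P(\cG)-(1-a)P(\cG-B)&=\E[(1_B-a)hg_0(1-g_1g_2)]\\
    &=\E[1_Bhg_0(1-g_1)]+\E[1_Bhg_0g_1(1-g_2)]-a\E[hg_0(1-g_1g_2)].
\end{align*}
By \eqref{eq: first} the last two expressions split into side terms of total weight at most
\[
    \sum_{S\in\cN_2}p^{|B\cup S|}+a\vol(\cN_1\cup\cN_2)\le q^{2/3}\Delta^{o(1)}\big(q^{2/3}+\Delta q^{3/2}\big)=o(q).
\]
Here we used that an edge in $\cN_2$ has at least $3r/2$ vertices outside $B$, and that the other members of $\cN_2$ are disjoint from $B$.

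In the first expression we condition on $\sigma\cap Y=J$. For each $J$ with $1_Bh=1$ we obtain the difference $P(\cN_0)-P(\cN_0\cup\cN_1[Y,J])$. If $\Phi_{B,Y}\ge1$, we regard it as two side terms. Otherwise we split it by \eqref{eq: first}, with total weight $\vol(\cN_1[Y,J])\le\Phi_{B,Y}$. Altogether the weight is at most $2\E[1_Bh\min(1,\Phi_{B,Y})]$. This is at most $2\E[\Phi_{B,Y}]\le24q$. By Harris' inequality given $B\subseteq\sigma$, and by \eqref{eq: inactive}, it is also at most $2\beta\E[1_Bh]\le2\beta a$.
\end{proof}

\paragraph{Rule 5.} Now all pending members are active. Choose one of them, with class $\cC$, and one of its vertices $w\notin T(\cC)$. Let $\cN_1$ be the set of pending members in $\cC$ that contain $w$, let $n=|\cN_1|$, and use the following expansion. Its main terms give the members of $\cN_1$ their own independent copy of $w$.

\begin{lemma}\label{lem: rule5}
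There is an expansion with main terms $(1-p)P(\cG\setminus\cN_1)$ and $pP((\cG\setminus\cN_1)\cup(\cN_1/\{w\}))$, and with side weight at most $\delta nq$.
\end{lemma}
\begin{proof}
Let $\cN_2$ be the set of other members through $w$ and let $\cN_0$ be the set of members avoiding $w$. Write $g_0=g_{\cN_0}$ and $g_i=g_{\cN_i/\{w\}}$ for $i=1,2$. We have $P(\cG)=\E[g_0(1-p+pg_1g_2)]$, and the main terms sum to $\E[g_0(1-p+pg_1)(1-p+pg_2)]$. The difference equals
\[
    p(1-p)\E[g_0(1-g_1)(1-g_2)].
\]
Two applications of \eqref{eq: first} split this into side terms of total weight at most $\sum_{B\in\cN_1}\sum_{S\in\cN_2}p^{|B\cup S|}$.

Fix $B\in\cN_1$. Since $w$ is not tied to $B$, the edges $S$ contribute at most $\gamma p^{|B|}\le\delta q/2$. Any other $S\in\cN_2$ is active. It does not lie in $\cC$, because the cores in $\cC$ avoid $w$. Hence
\[
    p^{2|B\cup S|}=p^{|B|+|S|+|B\triangle S|}\le(u_*q)^2M^{-6},
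\]
and these sets contribute at most $(M+L)u_*qM^{-3}=o(q)$.
\end{proof}

\subsection{Convergence of the expansion}
For a standard system $\cF$ and a system $\cG$ define
\[
    \Psi_\cF(\cG)=3\vol(\cF\setminus\cG)\log\Delta+\sum_{B\in\cG\setminus\cF}\psi(B),\qquad\psi(B)=q\left(1-\frac{|B|}{k}\right).
\]
As in Section~\ref{sec: odd}, we have $P(\cG)\le e^{\Psi_\cF(\cG)}P(\cF)$. Note that $\psi(B)\ge q/3$ if $B$ is not long.

\begin{lemma}\label{lem: potential}
In each of the five rules, $\Psi_\cF(\cG_i)\le\Psi_\cF(\cG)+15$ for every side term, and
\[
    \Sigma:=\sum_i|c_i|e^{\Psi_\cF(\cG_i)-\Psi_\cF(\cG)}\le1-q^2.
\]
\end{lemma}
\begin{proof}
A side term arises from $\cG$ by deleting or shortening members that meet a set of $\Delta^{o(1)}$ vertices. By Lemma~\ref{lem: cores} the first term of $\Psi_\cF$ increases by $o(1)$, and shortened cores add $o(1)$ to the second term. Removing one vertex from any other member adds at most $q/k$. An operation $/Q$ with $|Q|\le2k$ makes at most $2k\Delta$ such removals. In Rule 4, passing to $\cN_1[Y,J]$ and then applying \eqref{eq: first} makes at most $4k\Delta+k\Delta$. The total increase is thus at most $5q\Delta+o(1)\le15$.

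In Rule 1 we have $e^{15}p^{|B|}\le\psi(B)/2$. Indeed, if $|B|\le3r/2$, then $\psi(B)\ge q/4$ and $p^{|B|}<\delta q$, and otherwise $\psi(B)\ge q/k$ and $p^{|B|}\le q^{3/2}$. So $\Sigma\le e^{-\psi(B)}+\psi(B)/2\le1-q/(3k)$.

In Rules 2 and 5 we have $nq\le3$. By \eqref{eq: side23} and Lemma~\ref{lem: rule5},
\[
    \Sigma\le e^{o(nq)}\big((1-p)e^{-nq/3}+pe^{nq/k}\big)+e^{15}\delta nq\le1-\frac{(1-p_0)nq}{10}.
\]
Here we used $e^{-nq/3}\le1-nq/5$ and $p(e^{nq/k}-1)\le3pnq/k=o(nq)$.

In Rule 3 the main terms increase $\Psi_\cF$ by at most $q\Delta^{o(1)}$, because Rule 2 did not apply. Hence $\Sigma\le(1-q^{2/3})e^{q\Delta^{o(1)}}+q\Delta^{o(1)}\le1-q$.

In Rule 4 we have $\Sigma\le(1-a)e^{-q/3}+2e^{15}\beta a+o(q)\le1-q/4$.
\end{proof}

\section{The maximal zero-free region around the positive real axis}\label{sec: main}
\subsection{The induction hypothesis}
Put $\omega=(1-\sqrt{p_0})/6$, $\eta=(1-p_0^{1/4})/2$ and $\zeta=\eta\omega/128$. These constants do not depend on $\beta$. For $u>0$ and $y\ge0$ define
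\[
    \phi_u(y)=u^{1/4}\sqrt y+\zeta\chi_u(y),\qquad
    \chi_u(y)=\begin{cases}1&\text{if }u<1,\\(1+y)/2&\text{if }u=1,\\y+\omega&\text{if }u>1.\end{cases}
\]
From now on $\epsilon$ is sufficiently small in terms of $p_0,\beta,k,\Delta,p$, and $\tilde p$ satisfies \eqref{eq: close}. Constants in $O_p(\cdot)$ may depend on these five parameters, but not on $\cH$ or on the system.

\begin{proposition}\label{prop: induction}
For every standard system $\cG$ we have $\tilde P(\cG)\ne0$, and for every $C\in\cG$
\[
    \frac{\tilde P(\cG)}{\tilde P(\cG-C)}=\frac{P(\cG)}{P(\cG-C)}e^z\quad\text{with}\quad
    |z|\le\begin{cases}\epsilon q^2\log\Delta&\text{if $C$ is an edge},\\
    \frac\epsilon d\,\phi_{u(C)}\big(d\mu(\cG,C)\big)&\text{if $C$ is a core}.\end{cases}
\]
\end{proposition}

By \eqref{eq: Harris} both bounds are at most $\epsilon p^{|C|}\log\Delta$. We use induction on the size, so assume that the proposition holds for all standard systems of size less than $N$.

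Let $\cF$ and $\cG$ be two such systems, where the edges of $\cG$ belong to $\cF$. We pass from $\cF$ to $\cF\cap\cG$ by deleting members one by one, and then add the cores $C_1,C_2,\dots$ of $\cG\setminus\cF$ in some order. Let $u_j=u(C_j)$, and let $1-\mu_j$ be the factor by which $P$ changes when $C_j$ is added. Put $v=\vol(\cF\setminus\cG)$ and
\begin{equation}\label{eq: quantities}
    \nu=\frac{|\cG\setminus\cF|}{d},\quad x=\sum_j\mu_j,\quad\Pi=\prod_j(1-\mu_j),\quad W=\frac1d\sum_j\sqrt{u_j},\quad\Gamma=\frac1d\sum_j\phi_{u_j}(d\mu_j).
\end{equation}
Then $\Pi\le e^{-x}$. By \eqref{eq: Harris} and the induction hypothesis,
\begin{equation}\label{eq: comparison}
    \Pi\le\frac{P(\cG)}{P(\cF)}\le e^{2v}\Pi,\qquad\err_\cF(\cG)\le e^{2v}\Pi\big(e^{\epsilon(v\log\Delta+\Gamma)}-1\big).
\end{equation}
The Cauchy--Schwarz inequality gives
\begin{equation}\label{eq: Gamma}
    \Gamma\le\sqrt{xW}+\zeta\Gamma',\qquad\text{where }\Gamma'=\frac1d\sum_j\chi_{u_j}(d\mu_j)\le x+\nu.
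\end{equation}
We first derive a rough bound for arbitrary systems. Let $K=2u_*^{1/4}=O(\beta^{-1/4})$.

\begin{lemma}\label{lem: rough}
Let $\cF$ be a standard system and let $\cG$ be a system whose edges belong to $\cF$, both of size less than $N$. Then $\err_\cF(\cG)\le K\epsilon e^{\Psi_\cF(\cG)}$.
\end{lemma}
\begin{proof}
By Lemmas~\ref{lem: propagation} and~\ref{lem: potential} we may assume that $\cG$ is standard. Put $b=v\log\Delta+x+\nu$. Since $W\le\nu\sqrt{u_*}$, we have $v\log\Delta+\Gamma\le Kb$. Moreover $\Psi_\cF(\cG)\ge3v\log\Delta+0.8\nu$. If $K\epsilon\le0.4$, then \eqref{eq: comparison} gives
\[
    \err_\cF(\cG)\le K\epsilon b\,e^{2v-x+0.4b}\le K\epsilon b\,e^{-0.4b}e^{\Psi_\cF(\cG)}\le K\epsilon e^{\Psi_\cF(\cG)}.\qedhere
\]
\end{proof}

\subsection{The ratio at a core}
Now fix a standard system $\cG$ of size $N$ and a core $C\in\cG$ that contains no other member of $\cG$. Write $u=u(C)$, $y=d\mu(\cG,C)$ and $\Lambda=p^{|C|}/(1-p^{|C|})$.

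Call an edge $f\in\cG$ \emph{perfect} if $f\supseteq C$ and $f\setminus C$ is a core. Let $\cB$ be the set of these cores $f\setminus C$. Each $B\in\cB$ has $u(B)=1/u$. Let $\cF$ be obtained from $\cG$ by deleting $C$ and the perfect edges, and define $t\in[0,1]$ by $|\cB|=(1-t)d$. Every vertex of $C$ lies in at most $td$ members of $\cF$.

\begin{lemma}\label{lem: imperfect}
The number of cores in $\cF$ that meet $C$ is at most $t(\log\Delta)^{O_*(1)}$. Moreover,
\[
    \sum_{f}p^{|C\setminus f|/4}\le td,
\]
where $f$ runs over the edges in $\cF$ that meet $C$.
\end{lemma}
\begin{proof}
At most $kL$ cores meet $C$. If one of them lies in $\cF$, then by Lemma~\ref{lem: cores} some $v\in C$ and $w\notin C$ lie together in at least $c_*\Delta$ edges of $\cH$. At most $L$ of these edges are perfect, since $w$ lies in at most $L$ cores. Counting the edges through $v$ gives $|\cB|\le\Delta-c_*\Delta+L$. Thus $t\ge c_*/2$, which proves the first claim.

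The inequality $p^{j/4}\le1-j/|C|$ holds for $j=0$. It holds for $j=|C|-1\ge1$, because $p^{|C|/8}\le(u_*q)^{1/8}\le1/k$. By convexity it holds in between. So the sum is at most $\sum_f|f\cap C|/|C|\le td$.
\end{proof}

By \eqref{eq: deletion} we have
\begin{equation}\label{eq: ratio}
    \frac{P(\cG)}{P(\cG-C)}=\frac1{1+R},\qquad\text{where }R=\frac{p^{|C|}A_1}{A_0},\quad A_0=\frac{P(\cG)}{P(\cF)},\quad A_1=\frac{P((\cG-C)/C)}{P(\cF)}.
\end{equation}
We start with $A_0$. Let $\cN$ be the set of members of $\cF$ that meet $C$. By Lemma~\ref{lem: imperfect} we have $\vol(\cN)\log\Delta=o(t)$. The perfect edges are redundant in $\cG$, as they contain $C$. So \eqref{eq: first} writes $P(\cG)$ as $(1-p^{|C|})P(\cF\setminus\cN)$ plus terms of total weight $\vol(\cN)$, each with $\Psi_\cF\le3$. From \eqref{eq: comparison} and Lemma~\ref{lem: rough} we get
\begin{equation}\label{eq: A0}
    A_0=1-p^{|C|}+o(t),\qquad|\tilde A_0-A_0|\le o(t)\epsilon+O_p(\epsilon^2).
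\end{equation}

To estimate $A_1$ we follow the main terms of the five rules. Start with $\cG_0=(\cG-C)/C$. If $\cG_\tau$ is not standard, expand it and choose $\cG_{\tau+1}$ among the main terms, with the coefficients as probabilities. With the remaining probability the process dies. We also abandon the process once Rule 3 has been used $\lceil\Delta^{0.9}\rceil$ times. We write $\EE$ for the expectation with respect to this process.

If the process ends in a standard system, we define $v$ and the quantities in \eqref{eq: quantities} and \eqref{eq: Gamma} by comparing that system with $\cF$. We let $\nu',x',W'$ be the parts of $\nu,x,W$ that come from cores outside $\cB$. If the process dies or is abandoned, we set all these quantities, including $\Pi$, equal to $0$.

\begin{lemma}\label{lem: process}
We have $\nu'\le(1+o(1))t$, $\EE[x']\le3t/u$ and $\EE[W']\le(p_0^{1/4}+o(1))t/\sqrt u$. Moreover,
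\[
    A_1=\EE[\Pi]+O(\beta t/u),\qquad|\tilde A_1-A_1|\le\epsilon\big(\EE[\Pi\Gamma]+O(\beta^{3/4}t/u)\big)+O_p(\epsilon^2).
\]
\end{lemma}
\begin{proof}
Let $\cR_\tau=\cG_\tau\setminus(\cF\cup\cB)$. It contains all pending members of $\cG_\tau$. The members of $\cR_0$ are of the form $S\setminus C$ with $S\in\cN$, and for an edge $f$ we have
\begin{equation}\label{eq: residual}
    u(f\setminus C)=p^{|C\setminus f|}/u.
\end{equation}
If $f\setminus C$ is not long, then $|f\cap C|\ge(1-o(1))|C|$. Together with Lemma~\ref{lem: imperfect}, this shows that at most $(1+o(1))td$ members of $\cR_0$ are not long. The process first deletes the long ones, and after that Rule 1 never applies again. Since $|\cR_\tau|$ does not increase, the bound on $\nu'$ follows.

In every step, a member $B$ is treated in one of two ways. Either it is kept or deleted, or it is pending and for some $j\ge1$ it loses $j$ vertices with probability at most $p^j$ and is deleted otherwise. Consequently $\sum_{B\in\cR_\tau}\xi(B)$ is a supermartingale for each of the functions
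\[
    \xi_1(B)=q\min(u(B),u_*),\qquad
    \xi_2(B)=\sqrt{\min(u(B),u_*)}\cdot\begin{cases}1&\text{if $B$ is a core},\\ \sqrt p&\text{if $B$ is pending}.\end{cases}
\]
By \eqref{eq: residual} and Lemma~\ref{lem: imperfect}, the initial value for $\xi_1$ is at most $tdq/u+o(t)\le3t/u$. This bounds $\EE[x']$. An edge $f\in\cN$ is not perfect, so either $C\setminus f\ne\emptyset$ or $f\setminus C$ is pending. In both cases $\xi_2(f\setminus C)\le p^{1/4}p^{|C\setminus f|/4}/\sqrt u$, and Lemma~\ref{lem: imperfect} gives the bound on $\EE[W']$.

Define the \emph{loss} of a step as its side weight, plus $\vol(\cN)\log\Delta$ for the set $\cN$ removed in Rule 2 or 3, plus $\Delta^{-0.9}$ in Rule 3. We claim that the expected total loss is $O(\beta t/u)$. The deletions by Rule 1 contribute at most $4td\cdot\delta q+ktd\cdot q^{3/2}=O(\delta t)$, where the first term accounts for the edges in $E_C$. For the other rules we use the supermartingale given by
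\[
    \xi_3(B)=\delta q+\min\big(2\beta p^{|B|},q\Delta^{0.2}\big).
\]
In Rules 2 and 5 its expected decrease is at least $(1-p_0)\delta nq$. In Rules 3 and 4 it is at least $\xi_3(B)$, and in Rule 3 we have $\xi_3(B)\ge q\Delta^{0.2}$. By \eqref{eq: side23} and Lemmas~\ref{lem: rule4} and~\ref{lem: rule5}, the loss is always at most $(1-p_0)^{-1}$ times the expected decrease. After the deletions by Rule 1 the supermartingale is at most $O(\delta t)+2\beta tdq/u+o(t)$. Since $\delta\le12\beta/u$, the claim follows.

Every use of Rule 2 lowers the total size of the pending members by at least $M$, so this rule is used at most $2k\Delta/M$ times. By \eqref{eq: side23} and the limit on Rule 3, the first term of $\Psi_\cF(\cG_\tau)$ is always $o(1)$. The second term is $O(1)$. By Lemmas~\ref{lem: potential} and~\ref{lem: rough}, every system $\cG'$ that occurs as a state or as a side term therefore satisfies
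\begin{equation}\label{eq: bounded}
    P(\cG')/P(\cF)=O(1),\qquad\err_\cF(\cG')=O(K\epsilon).
\end{equation}

Substituting the expansions into each other writes $P(\cG_0)$ as a sum over the standard end states, the abandoned states and the side terms. The process makes $O_p(1)$ steps, so replacing $p$ by $\tilde p$ in the coefficients changes $A_1$ by $O_p(\epsilon^2)$. By the claim and Markov's inequality, the side terms and the abandoned states have total weight $O(\beta t/u)$, and we estimate them by \eqref{eq: bounded}. For the standard end states we use \eqref{eq: comparison}. There $\Gamma=O_*(1)$, and $\EE[v\log\Delta]=O(\beta t/u)$ by the claim. Since $K\beta=O(\beta^{3/4})$, both estimates for $A_1$ follow.
\end{proof}

Put
\[
    \kappa=\frac{d\Lambda}{1+\Lambda\EE[\Pi]}=(e+o(1))u,\qquad\bar y=\kappa\EE[\Pi]\le3u.
\]
By \eqref{eq: A0} we have $\tilde P(\cG)\ne0$. By \eqref{eq: ratio} we have $y=dR/(1+R)$, and in Proposition~\ref{prop: induction} we can take $z$ with $|z|=|\tilde R-R|/(1+R)+O_p(\epsilon^2)$. Inserting \eqref{eq: A0} and Lemma~\ref{lem: process}, and using $\Lambda=o(1)$, we obtain
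\begin{equation}\label{eq: z}
    y=\bar y+O(\beta t),\qquad\frac{d|z|}{\epsilon}\le\kappa\EE[\Pi\Gamma]+O(\beta^{3/4}t)+O_p(\epsilon).
\end{equation}

\subsection{Contraction}
We keep the notation of the previous subsection. Since $\Pi\le e^{-x}$, we always have
\begin{equation}\label{eq: pointwise}
    \kappa\Pi x\le(1+o(1))u.
\end{equation}
For $u=1$ we need a finer estimate. This is where the exact value of $\lambda_c(\Delta)$ enters. Let $\rho=q/((1-q)\lambda_c(\Delta))$, so that $\rho<1$ by \eqref{eq: standing}.

\begin{lemma}\label{lem: critical}
If $u=1$, then $\kappa\EE[\Pi x]\le1-(1-\rho)/2+o(t)$.
\end{lemma}
\begin{proof}
The product $\Pi$ has at most $m=(1+t)d$ factors, so $\Pi\le(1-x/m)^m$. Differentiation gives
\[
    F(m):=\max_{0\le x\le m}(dx-1)\left(1-\frac xm\right)^m=d\left(1-\frac{1+1/d}{m+1}\right)^{m+1}.
\]
We have $F(d)=(d-1)^{d+1}/d^d=1/\lambda_c(\Delta)$, and the derivative of $\log F$ is $O(d^{-2})$ on $[d,2d]$. Hence $\Lambda F(m)\le\rho+o(t)$, and so $d\Lambda\Pi x\le\rho+o(t)+\Lambda\Pi$. Now take expectations and divide by $1+\Lambda\EE[\Pi]\le2$.
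\end{proof}

We call the core $C$ \emph{critical} if $u=1$ and $\sqrt{\bar y}\ge\omega/4$.

\begin{lemma}\label{lem: contraction}
We have
\[
    \kappa\EE[\Pi\Gamma]\le\phi_u(\bar y)-\zeta\cdot\begin{cases}t/2+(1-\rho)/4&\text{if $C$ is critical},\\ \omega/4&\text{otherwise}.\end{cases}
\]
\end{lemma}
\begin{proof}
Put $s=u^{1/4}\sqrt{\bar y}$. By \eqref{eq: Gamma} the left-hand side is at most $I_1+\zeta I_2$, where $I_1=\kappa\EE[\Pi\sqrt{xW}]$ and $I_2=\kappa\EE[\Pi\Gamma']$.

By the Cauchy--Schwarz inequality, $I_1^2\le\bar y\,\kappa\EE[\Pi xW]$. We have $W\le(1-t)/\sqrt u+W'$, so \eqref{eq: pointwise} and Lemma~\ref{lem: process} give
\[
    \kappa\EE[\Pi xW]\le\frac{1-t}{\sqrt u}\,\kappa\EE[\Pi x]+(1-2\eta+o(1))t\sqrt u.
\]
Using Lemma~\ref{lem: critical} if $u=1$ and \eqref{eq: pointwise} otherwise, we find
\begin{equation}\label{eq: I1}
    I_1\le\left(1-\frac{\eta t}{2}\right)s+\begin{cases}0&\text{if }u=1,\\o(1)&\text{if }u\ne1.\end{cases}
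\end{equation}
As $64\zeta/\omega=\eta/2$, it remains to prove that
\begin{equation}\label{eq: I2}
    I_2\le\chi_u(\bar y)+\frac{64}{\omega}ts-\begin{cases}t/2+(1-\rho)/4&\text{if $C$ is critical},\\ \omega/3&\text{otherwise}.\end{cases}
\end{equation}
The cores outside $\cB$ contribute at most $x'+\nu'$ to $\Gamma'$, where $\nu'\le2t$. Also $\nu\le1+o(1)$. We distinguish three cases.
\begin{itemize}
\item Let $u<1$. Then $u\le\sqrt{p_0}=1-6\omega$, because $2|C|-k$ is a positive integer. We have $\Gamma'\le x+\omega+2t$ and $\bar y\le\min(3,2s)$. By \eqref{eq: pointwise},
\[
    I_2\le(1+o(1))u+\omega\bar y+2t\bar y\le1-2\omega+4ts.
\]
\item Let $u>1$. Then $\Gamma'\le\nu+x'$, so $I_2\le\chi_u(\bar y)-\omega+o(1)+\kappa\EE[\Pi x']$. If $\sqrt{\bar y}\ge\omega/4$, then the last term is at most $9t\le36ts/\omega$. Otherwise the Cauchy--Schwarz inequality and \eqref{eq: pointwise} bound it by
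\[
    \sqrt{\bar y\,\kappa\EE[\Pi xx']}\le2\sqrt{\bar y}\le\omega/2.
\]
\item Let $u=1$. If $C$ is not critical, then $\Gamma'\le2+x$ gives
\[
    I_2\le2\bar y+\sqrt{\bar y\,\kappa\EE[\Pi x^2]}\le4\sqrt{\bar y}\le\omega\le\chi_1(\bar y)-1/3.
\]
If $C$ is critical, we use $\Gamma'\le(1+x)/2+x'+2t$. By Lemmas~\ref{lem: process} and~\ref{lem: critical},
\[
    I_2\le\frac{\bar y+\kappa\EE[\Pi x]}{2}+15t\le\chi_1(\bar y)-\frac{1-\rho}{4}-\frac t2+16t,
\]
and $16t\le64ts/\omega$.
\end{itemize}
In each case \eqref{eq: I2} follows.
\end{proof}

\subsection{Proof of the main theorem}

\begin{proof}[Proof of Proposition~\ref{prop: induction}]
The empty system has $\tilde P=1$. Let $\cG$ be a standard system of size $N>0$ and let $C\in\cG$.

Suppose that $C$ is an edge, and put $\cF=\cG-C$. Then $\Psi_\cF(\cF/C)\le q\Delta+o(1)\le3$. By \eqref{eq: deletion} and Lemma~\ref{lem: rough} we can take $|z|=O(K\epsilon q^2)\le\epsilon q^2\log\Delta$.

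If $C$ is a core that contains another member of $\cG$, then $g_\cG=g_{\cG-C}$ and $z=0$.

For any other core we combine \eqref{eq: z} with Lemma~\ref{lem: contraction}. If $C$ is critical, then $\bar y\ge\omega^2/16$, so $\phi_1(\bar y)\le\phi_1(y)+O(\beta t)$. Therefore
\[
    \frac{d|z|}{\epsilon}\le\phi_1(y)-\left(\frac\zeta2-O(\beta^{3/4})\right)t-\frac{\zeta(1-\rho)}{4}+O_p(\epsilon).
\]
If $C$ is not critical, then $\phi_u(\bar y)\le\phi_u(y)+O(u_*^{1/4}\sqrt\beta)$, and therefore
\[
    \frac{d|z|}{\epsilon}\le\phi_u(y)-\frac{\zeta\omega}{4}+O(\beta^{1/4})+O_p(\epsilon).
\]
The constants in $O(\cdot)$ depend only on $p_0$. We choose first $\beta$ small, then $\Delta$ large and finally $\epsilon$ small. In both cases this gives $d|z|\le\epsilon\phi_u(y)$, which completes the induction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm: main}]
Put $p_0=\lambda_0/(1+\lambda_0)$. Choose $\Delta_0$ so that Proposition~\ref{prop: induction} holds under \eqref{eq: standing} for all $\Delta\ge\Delta_0$. Let $\Delta\ge\Delta_0$, let $0<\lambda\le\lambda_0$ with $\lambda<\lambda_c(k,\Delta)$, and put $p=\lambda/(1+\lambda)$. Then $p\le p_0$ and $q/(1-q)<\lambda_c(\Delta)$.

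The sequence $\lambda_c(\cdot)$ decreases to $0$. After increasing $\Delta$, which only enlarges $\HH$, we may thus assume \eqref{eq: standing}. For every $\cH\in\HH$ the system $E$ is standard. Hence $\tilde P(E)\ne0$ for all $\tilde p$ in a neighborhood of $p$ that does not depend on $\cH$. This means that $\lambda\in\mathcal{U}_{\Delta,k}$, and we can take $U=\mathcal{U}_{\Delta,k}$.
\end{proof}

\begin{thebibliography}{99}
\bibitem{Barvinok} A. Barvinok. \emph{Combinatorics and Complexity of Partition Functions}. Springer, 2016.
\bibitem{BencsBuys} F. Bencs and P. Buys. Optimal zero-free regions for the independence polynomial of bounded degree hypergraphs. arXiv:2306.00122.
\bibitem{BGGGS} I. Bez\'akov\'a, A. Galanis, L. A. Goldberg, H. Guo and D. \v{S}tefankovi\v{c}. Approximation via correlation decay when strong spatial mixing fails. \emph{SIAM J. Comput.} 48, 2019.
\bibitem{BBGPR} D. de Boer, P. Buys, L. Guerini, H. Peters and G. Regts. Zeros, chaotic ratios and the computational complexity of approximating the independence polynomial. arXiv:2104.11615.
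\bibitem{BDK} M. Bordewich, M. Dyer and M. Karpinski. Path coupling using stopping times and counting independent sets and colorings in hypergraphs. \emph{Random Structures Algorithms} 32, 2008.
\bibitem{FGWWY} W. Feng, H. Guo, C. Wang, J. Wang and Y. Yin. Towards derandomising Markov chain Monte Carlo. \emph{FOCS}, 2023.
\bibitem{GMPST} D. Galvin, G. McKinley, W. Perkins, M. Sarantis and P. Tetali. On the zeroes of hypergraph independence polynomials. arXiv:2211.00464.
\bibitem{HSZ} J. Hermon, A. Sly and Y. Zhang. Rapid mixing of hypergraph independent sets. \emph{Random Structures Algorithms} 54, 2019.
\bibitem{JMP} V. Jain, C. Mizgerd and H. T. Pham. A general counting and sampling Lov\'asz local lemma. arXiv:2609.23671.
\bibitem{LLY} L. Li, P. Lu and Y. Yin. Correlation decay up to uniqueness in spin systems. \emph{SODA}, 2013.
\bibitem{LWYZZ} H. Liu, C. Wang, Y. Yin, Y. Zhang and C. Zhou. A counting and sampling Lov\'asz local lemma. arXiv:2608.08616.
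\bibitem{LiuLu} J. Liu and P. Lu. FPTAS for counting monotone CNF. \emph{SODA}, 2015.
\bibitem{LSS1} J. Liu, A. Sinclair and P. Srivastava. The Ising partition function: zeros and deterministic approximation. \emph{J. Stat. Phys.} 174, 2019.
\bibitem{LSS2} J. Liu, A. Sinclair and P. Srivastava. A deterministic algorithm for counting colorings with $2\Delta$ colors. \emph{FOCS}, 2019.
\bibitem{LWYY} J. Liu, C. Wang, Y. Yin and Y. Yu. Phase transitions via complex extensions of Markov chains. \emph{STOC}, 2025.
\bibitem{PatelRegts} V. Patel and G. Regts. Deterministic polynomial-time approximation algorithms for partition functions and graph polynomials. \emph{SIAM J. Comput.} 46, 2017.
\bibitem{PetersRegts} H. Peters and G. Regts. On a conjecture of Sokal concerning roots of the independence polynomial. \emph{Michigan Math. J.} 68, 2019.
\bibitem{SlySun} A. Sly and N. Sun. Counting in two-spin models on $d$-regular graphs. \emph{Ann. Probab.} 42, 2014.
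\bibitem{WangYin} C. Wang and Y. Yin. A sampling Lov\'asz local lemma for large domain sizes. \emph{FOCS}, 2024.
\bibitem{Weitz} D. Weitz. Counting independent sets up to the tree threshold. \emph{STOC}, 2006.
\end{thebibliography}
\end{document}
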